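\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Markov type, superreflexivity, and embeddings of graphs with large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a theorem of Maurey--Pisier type for Markov type. If $p$ is the supremum of the Markov types of an infinite-dimensional Banach space $X$, then for every $g$ some finite graph of girth at least $g$ and minimum degree at least $3$ embeds into $X$ with distortion $O(g^{1-1/p})$. The exponent is optimal for every such $X$. It follows that a Banach space contains such graphs of arbitrarily large girth with uniformly bounded distortions if and only if it is not superreflexive.
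\end{abstract}

\section{Introduction}

A local property of Banach spaces can often be described both by an inequality and by a family of finite objects whose presence is the only reason for that inequality to fail. For Rademacher type these objects are the spaces $\ell_p^n$, by the theorem of Maurey and Pisier \cite{MP76}, or, in metric terms, the Hamming cubes \cite{BMW86}. For superreflexivity one can use binary trees \cite{Bou86} or diamond graphs \cite{JS09}. We refer to \cite{Nao12} for an account of this part of the Ribe program. Our purpose is to show that for Markov type this role is played by graphs of large girth, and to determine which Banach spaces contain such graphs.

All Banach spaces are real. Graphs are simple and carry their shortest path metrics. We write $c_X(G)$ for the infimum of the distortions of embeddings of $G$ into $X$.

\begin{definition}
For a Banach space $X$ and an integer $g\ge3$, let $\gamma_X(g)$ be the infimum of $c_X(G)$ over all finite connected graphs $G$ with minimum degree at least $3$ and girth at least $g$.
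\end{definition}

The problem of estimating $\gamma_X$ goes back to Linial, London and Rabinovich \cite{LLR95}; see also \cite[Open Problems 1 and 7]{Lin02}, where it is stated for $\ell_2$ and $\ell_1$. Linial, Magen and Naor \cite{LMN02} obtained a lower bound of order $\sqrt g$ for regular graphs in $\ell_2$, and the assumption of regularity was removed in \cite{BLMN05}. In the other direction, Ostrovskii \cite{Ost12} answered a question from \cite{LMN02} by proving that $\gamma_{\ell_1}$ is bounded. His embeddings are built from cuts, and they transfer to the spaces which contain $\ell_1^n$ uniformly, that is, to spaces of trivial type.

The lower bounds come from the following notion.

\begin{definition}[\cite{Bal92}]
A Banach space $X$ has {\it Markov type} $p\in[1,2]$ with constant $K$ if
\begin{equation}\label{E:MT}
\E\|f(Z_n)-f(Z_0)\|^p\le K^p\, n\, \E\|f(Z_1)-f(Z_0)\|^p
\end{equation}
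for every stationary reversible Markov chain $(Z_n)$ on a finite set $\Omega$, every $f:\Omega\to X$ and every $n\in\bbN$. Every space has Markov type $1$. We denote by $p(X)$ the supremum of the Markov types of $X$.
\end{definition}

If $G$ has minimum degree at least $3$ and girth at least $g$, then each of the first $\lfloor g/2\rfloor$ steps of the simple random walk on $G$ increases the expected distance from the starting point by at least $1/3$. Hence
\begin{equation}\label{E:Drift}
\E\, d_G(Z_0,Z_{\lfloor g/2\rfloor})\ge g/9,
\end{equation}
and Markov type $p$ with constant $K$ implies, as in \cite{LMN02,BLMN05}, that
\begin{equation}\label{E:Lower}
\gamma_X(g)\ge \frac{g^{1-1/p}}{9K}.
\end{equation}
This argument uses only the average behavior of an embedding at two scales. Our main result is that it nevertheless gives the correct exponent in every infinite-dimensional space.

\begin{theorem}\label{T:Main}
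There is an absolute constant $C$ such that for every infinite-dimensional Banach space $X$ and all integers $g,k\ge3$ there exists a finite connected graph $G$ with minimum degree at least $k$, girth at least $g$, and
\[c_X(G)\le C g^{1-1/p(X)}.\]
Consequently, by \eqref{E:Lower},
\[\lim_{g\to\infty}\frac{\log\gamma_X(g)}{\log g}=1-\frac1{p(X)}.\]
\end{theorem}

The spaces with $p(X)=1$ were identified recently. In the next statement the ``if'' part is proved in \cite{OAI26}, and the ``only if'' part follows from \cite{Pis75,NPSS06}.

\begin{theorem}[\cite{OAI26,Pis75,NPSS06}]\label{T:OAI}
A Banach space is superreflexive if and only if it has Markov type $p$ for some $p>1$.
\end{theorem}

The proof in \cite{OAI26} produces, in each non-superreflexive space, reversible chains which move at linear speed with a fixed positive probability. Combining Theorem~\ref{T:OAI} with Theorem~\ref{T:Main}, we get bilipschitz copies of whole graphs.

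\begin{corollary}\label{C:Super}
A Banach space $X$ is not superreflexive if and only if there are finite connected graphs with minimum degrees at least $3$ and girths tending to infinity which embed into $X$ with uniformly bounded distortions. In this case one can also make the minimum degrees tend to infinity and bound the distortions by an absolute constant.
\end{corollary}

Since there are non-reflexive spaces of type $2$ \cite{Jam78}, one cannot replace Markov type by Rademacher type in the formula of Theorem~\ref{T:Main}.

For $\ell_2$-sums we find the order of $\gamma$ exactly. Denote by $M_X(g)$ the least $M$ such that
\[\E\|f(Z_n)-f(Z_0)\|^2\le M^2\,\E\|f(Z_1)-f(Z_0)\|^2\]
for all $n\le g$ and all chains and maps as in \eqref{E:MT}.

\begin{theorem}\label{T:Sum}
There is an absolute constant $C$ such that for every Banach space $X\ne\{0\}$ and every $g\ge3$,
\[\frac{g}{9M_X(g)}\le\gamma_{\ell_2(X)}(g)\le \frac{Cg}{M_X(g)}.\]
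In particular, $X$ has Markov type $2$ if and only if $\inf_g\gamma_{\ell_2(X)}(g)/\sqrt g>0$.
\end{theorem}

\begin{remark}
The graphs which we construct depend on $X$. Unlike the graphs in \cite{Ost12}, they need not be regular, and we have no bound on their maximum degrees. We make no claim about regular graphs or about graphs of bounded degree.
\end{remark}

\section{Proof of Theorem~\ref{T:Main}}

\subsection{Outline of the proof}

It is convenient to allow increments which are not differences of a function on the state space. Such chains are also used in \cite{OAI26}.

\begin{definition}
A {\it walk} in $X$ is given by a finite set $\Omega$ and a finitely supported probability measure $\nu$ on $\Omega\times X\times\Omega$ which is invariant under $(x,v,y)\mapsto(y,-v,x)$. Let $\pi$ be the first marginal of $\nu$; states of measure zero are discarded. We choose $Z_0$ according to $\pi$. Given the past, and given that $Z_{i-1}=x$, we choose $(\xi_i,Z_i)$ according to $\nu(x,\cdot,\cdot)/\pi(x)$. We put $S_n=\xi_1+\dots+\xi_n$ and denote the walk by $(S_n)$.

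The walk is a {\it unit walk} if $\|\xi_1\|\le1$ almost surely. It is {\it exact} if $\xi_i=f(Z_i)-f(Z_{i-1})$ for some $f:\Omega\to X$.
\end{definition}

The triples $(Z_0,S_n,Z_n)$ and $(Z_n,-S_n,Z_0)$ have the same law, so $S_n$ is symmetric. The class of walks is closed under passing from $(S_n)_n$ to $(S_{tn})_n$, under applying an odd map to the increments, and under adding independent walks. For a random vector $S$ we write $\|S\|_r=(\E\|S\|^r)^{1/r}$.

\begin{definition}\label{D:Esc}
Let $g\ge3$ and $D\ge1$. We say that $X$ has {\it $(g,D)$-escaping walks} if for every $n\in\bbN$ and $\delta>0$ there is a walk in $X$ with
\[\PP(\|S_1\|>D)\le\delta\quad\text{and}\quad \PP(\|S_j\|<\min\{j,g\})\le\delta\quad(1\le j\le n).\]
\end{definition}

Theorem~\ref{T:Main} is the combination of the following two statements.

\begin{proposition}\label{P:Walks}
Every infinite-dimensional Banach space $X$ has $(g,16g^{1-1/p(X)})$-escaping walks for every $g\ge3$.
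\end{proposition}

\begin{proposition}\label{P:Graphs}
Suppose that an infinite-dimensional Banach space $X$ has $(g,D)$-escaping walks. Then for every $k\ge3$ there is a finite connected graph $G$ with minimum degree at least $k$, girth at least $g$, and $c_X(G)\le CD$, where $C$ is an absolute constant.
\end{proposition}

The difficulty in Proposition~\ref{P:Walks} is that \eqref{E:MT} may fail because of rare events, whereas we need almost all trajectories to move fast. In Step~1 we show that unit walks already determine $p(X)$, and we bound all their moments. In Step~2 we add independent copies of an almost extremal unit walk. The number of copies is too small to affect the rate of growth, but large enough to make the norm of the sum concentrate.

Proposition~\ref{P:Graphs} is proved in the last two steps. In Step~3 we sample a graph from the walk and obtain a map which is bilipschitz up to distance $g$. In the final step we take care of larger distances by gluing many perturbed translates of this graph along sparse sets of vertices.

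\subsection{Step 1}

We start with two elementary lemmas. The first one is the lattice lift from \cite[Section~2]{OAI26}.

\begin{lemma}\label{L:Lift}
For every walk $(S_j)$, every $n\in\bbN$ and every $\delta>0$, there is an exact walk $(S'_j)$ such that $\|S_1'\|_r\le\|S_1\|_r$ for all $r\ge1$, and the law of $(S_1',\dots,S_n')$ is at least $1-\delta$ times the law of $(S_1,\dots,S_n)$.
\end{lemma}

\begin{proof}
Let $\pm v_1,\dots,\pm v_d$ be the nonzero values of $\xi_1$. Add to the state an independent uniformly distributed point $z\in\{1,\dots,L\}^d$. An increment $\pm v_i$ changes $z_i$ by $\pm1$. If this would move $z$ out of the box, the whole step is replaced by a stay with zero increment. The new walk is exact, with $f(x,z)=\sum z_iv_i$. If $L$ is large, then with probability at least $1-\delta$ the initial point $z$ is so far from the boundary that none of the first $n$ steps can be replaced.
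\end{proof}

Thus Markov type $p$ with constant $K$ implies that $\|S_n\|_p\le Kn^{1/p}\|S_1\|_p$ for all walks. Also, the walks in Definition~\ref{D:Esc} may be assumed to be exact.

\begin{lemma}\label{L:Times}
Let $(S_n)$ be a walk and $r\ge1$.
\begin{itemize}
\item[{\rm(a)}] If $0\le s\le t$, then $\|S_{2s}\|_r\le2\|S_t\|_r$.
\item[{\rm(b)}] If $T$ is a random time independent of the walk and $\PP(T\ge n/2)\ge1/2$, then $\|S_n\|_r\le4\|S_T\|_r+\|S_1\|_r$.
\item[{\rm(c)}] If $n\le 2g$ is even and $j\ge1$, then $\|S_j\|_r\ge\dfrac{\min\{j,g\}}{4g}\|S_n\|_r$.
\end{itemize}
\end{lemma}

\begin{proof}
From one point with law $\pi$ run three conditionally independent trajectories of lengths $s$, $s$ and $t-s$, with displacements $U,V,W$. By reversibility, $U-W$ and $V-W$ are distributed as $S_t$, and $U-V$ is distributed as $S_{2s}$. This proves (a). For (b), apply (a) with $s=\lfloor n/2\rfloor$ to each value $t\ge n/2$ of $T$. For (c), write $n$ as a sum of $\lceil g/j\rceil\le 2g/\min\{j,g\}$ even numbers between $0$ and $2j$, and use (a) and the triangle inequality.
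\end{proof}

For $\beta\in[\frac12,1]$ we say that $X$ satisfies $(H_\beta)$ if there is $A<\infty$ such that
\[\E\|S_n\|\le An^\beta\quad\text{for all unit walks in $X$ and all }n\in\bbN.\]
This is a first moment version of the bounded increment Markov type considered in \cite{NP08}. Markov type $p$ implies $(H_{1/p})$. The next lemma says that $(H_\beta)$ can be localized to arbitrary sets of states.

\begin{lemma}\label{L:Operator}
Assume $(H_\beta)$. For a unit walk and $n\ge2$ define an operator on $L_2(\pi)$ by
\[\mathcal K\varphi(x)=\frac1n\sum_{t=1}^n\E\big[\|S_t\|\,\varphi(Z_t)\ \big|\ Z_0=x\big].\]
Then $\|\mathcal K\|\le C_0An^\beta$, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
The operator is self-adjoint and has nonnegative entries, so it suffices to estimate $\langle\varphi,\mathcal K\varphi\rangle$ for $\varphi>0$ with $\|\varphi\|_2=1$. Let $P$ be the transition operator of $(Z_t)$, let $\lambda=1-\frac1n$, and put
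\[\psi=\frac1n\sum_{j\ge0}\lambda^jP^j\varphi.\]
Then $\|\psi\|_2\le1$ and $\psi=\varphi/n+\lambda P\psi$.

Consider the following walk $(\tilde S_t)$ on $\Omega\times\{0,1\}$. With probability $1/n$ it changes the second coordinate, with zero increment. Otherwise it makes a step of the original walk if the second coordinate is $1$, and stays with zero increment if the second coordinate is $0$. Its stationary measure $\tilde\pi$ is the product of $\pi$ and the uniform measure. We denote the other associated objects by $\tilde\nu,\tilde P,\tilde Z_t$.

Let $h(\cdot,1)=\psi$ and $h(\cdot,0)=\varphi+\psi$. Then $\|h\|_2^2\le\frac52$, and
\[\tilde Ph(\cdot,1)=\lambda P\psi+\frac{\varphi+\psi}n=\Big(1+\frac1n\Big)\psi,\qquad
\tilde Ph(\cdot,0)=\lambda\varphi+\psi.\]
Hence $\lambda\tilde Ph\le h$.

We now perform a Doob transform. The measure
\[(u,v,w)\mapsto\lambda h(u)h(w)\tilde\nu(u,v,w)/\|h\|_2^2\]
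is invariant under reversal, and its first marginal is at most $h^2\tilde\pi/\|h\|_2^2$. Adding the missing mass at the triples $(u,0,u)$, we get a unit walk. In this walk a trajectory of length $3n$ from $u$ to $w$ has at least $\lambda^{3n}h(u)h(w)/\|h\|_2^2$ times its former probability. Therefore $(H_\beta)$ gives
\begin{equation}\label{E:Doob}
\lambda^{3n}\,\E\big[h(\tilde Z_0)\|\tilde S_{3n}\|h(\tilde Z_{3n})\big]\le\tfrac52A(3n)^\beta.
\end{equation}

For $1\le a,t\le n$ consider the event that the second coordinate starts at $0$ and, during the first $3n$ steps, changes exactly at the steps $a$ and $a+t+1$. These events are disjoint, and each has probability at least $\lambda^{3n}/(2n^2)$. On such an event exactly $t$ steps of the original walk are made, and both endpoints lie in the layer where $h\ge\varphi$. So the left-hand side of \eqref{E:Doob} is at least $\frac12\lambda^{6n}\langle\varphi,\mathcal K\varphi\rangle$. It remains to note that $\lambda^n\ge\frac14$.
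\end{proof}

\begin{lemma}\label{L:Moments}
Assume $(H_\beta)$ and let $r>2$. There is $C=C(A,\beta,r)$ such that $\|S_n\|_r\le Cn^\beta$ for all unit walks and all $n$.
\end{lemma}

\begin{proof}
Let $a(n)$ be the supremum of $\|S_t\|_r$ over all unit walks and all $t\le n$, so that $a(n)\le n$. Fix a unit walk and integers $n\ge2$ and $m\ge3$. Let $T_1,\dots,T_m$ be uniformly distributed in $\{1,\dots,n\}$, independent of each other and of the walk, and let $T=\sum T_i$. Cut the trajectory into consecutive blocks of lengths $T_1,\dots,T_m$. Let $\eta_i$ be the norm of the displacement in the $i$th block, and let $\eta^*$ be the third largest of these numbers. Then $\|\eta_i\|_r\le a(n)$,
\[\|S_T\|\le2\max_i\eta_i+m\eta^*,\qquad\text{and}\qquad
(\eta^*)^r\le\sum_{i<j<l}\eta_i^{(r-1)/2}\,\eta_j\,\eta_l^{(r-1)/2}.\]

By the Markov property, the expectation of a term of the last sum equals $\langle\varphi_1,\mathcal K\varphi_2\rangle$. Here $\varphi_1$ is the conditional expectation of $\eta_i^{(r-1)/2}$ given the state at the beginning of the $j$th block, and $\varphi_2$ is that of $\eta_l^{(r-1)/2}$ given the state at the end of the $j$th block. Both functions have $L_2(\pi)$-norm at most $a(n)^{(r-1)/2}$. Lemma~\ref{L:Operator} yields
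\[\|m\eta^*\|_r\le\big(m^{r+3}C_0An^\beta\, a(n)^{r-1}\big)^{1/r}\le a(n)+m^{r+3}C_0An^\beta.\]
Since $\|\max_i\eta_i\|_r\le m^{1/r}a(n)$, we get
\[\|S_T\|_r\le3m^{1/r}a(n)+m^{r+3}C_0An^\beta.\]
The law of $T$ is symmetric about $m(n+1)/2$, so Lemma~\ref{L:Times}(b) applies to all times up to $mn$. Thus
\[a(mn)\le12m^{1/r}a(n)+4m^{r+3}C_0An^\beta+1.\]
As $1/r<\beta$, we can fix $m$ with $12m^{1/r}\le m^\beta/2$. Then the sequence $a(m^i)/m^{i\beta}$ is bounded, and the lemma follows because $a$ is nondecreasing.
\end{proof}

\begin{lemma}\label{L:Type}
If $X$ satisfies $(H_\beta)$, then $X$ has Markov type $p$ whenever $1\le p<1/\beta$.
\end{lemma}

\begin{proof}
Fix $s\in(p,1/\beta)$. In this proof $C$ denotes constants depending only on $A,\beta,p,s$. We first show that every unit walk satisfies
\begin{equation}\label{E:Sparse}
\E\|S_n\|^s\le Cn\alpha,\qquad\text{where }\alpha=\PP(\xi_1\ne0).
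\end{equation}
We may assume that $\alpha>0$.

Add a new state $e$ for each triple $e=(x,v,y)$ in the support of $\nu$, and put mass $\nu(e)/4$ on each of
\[(x,v/2,e),\quad(e,-v/2,x),\quad(e,v/2,y),\quad(y,-v/2,e).\]
This defines a walk $(S'_i)$ with states $Z_i'$ and stationary measure $\pi'$. With probability $\frac12$ it starts in $\Omega$. In that case each pair of its steps is, with equal probabilities, a step of the original walk or a return with zero displacement. By Lemma~\ref{L:Times}(b) with a binomial time $T$, and since $\E\|S_1\|^s\le\alpha$, it suffices to prove that $\E\|S'_{2n}\|^s\le Cn\alpha$.

Let $B$ be the set of new states with $v\ne0$, so that $\pi'(B)=\alpha/2$. Only the steps which enter or leave $B$ have nonzero increments, and these have norm at most $\frac12$. Start the walk from the normalized restriction of $\pi'$ to $B$ and observe it at its successive visits to $B$. An excursion from $B$ and its reversal are equally likely, so we obtain a unit walk $(\hat S_a)$. Put
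\[W=\sup_{a\ge0}\frac{1+\|\hat S_a\|}{(1+a)^{1/s}}.\]
Choose $r>2$ with $r(1/s-\beta)>1$. Bounding the supremum of $r$th powers by their sum and using Lemma~\ref{L:Moments}, we get $\|W\|_s\le\|W\|_r\le C$.

Let $J$ be the number of $i\in\{0,\dots,2n\}$ with $Z_i'\in B$. If $J=0$, then $S'_{2n}=0$. Hence
\[\E\|S'_{2n}\|^s=\frac\alpha2\sum_{i=0}^{2n}\E\Big[\frac{\|S'_{2n}\|^s}{J}\ \Big|\ Z_i'\in B\Big].\]
Extend the stationary walk to negative times. Given that $Z'_i\in B$, the trajectories read forward and backward from time $i$ define random variables $W_+$ and $W_-$ distributed as $W$. Each of these trajectories makes at most $J-1$ further visits to $B$ within the time interval $[0,2n]$, so $\|S'_{2n}\|\le(W_++W_-)J^{1/s}$. Thus each of the conditional expectations is at most $C$, and \eqref{E:Sparse} follows.

Now let $(S_n)$ be any walk. For $j\in\mathbb Z$ let $S_n^{(j)}$ be the sum of those $\xi_i$, $i\le n$, for which $2^{j-1}<\|\xi_i\|\le2^j$, and let $\alpha_j$ be the probability that $\xi_1$ satisfies this condition. Put
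\[b_j=\big\lceil2^{-j}\|S_n^{(j)}\|\big\rceil,\qquad R=\Big(\sum_j2^{jp}b_j^s\Big)^{1/p}.\]
By \eqref{E:Sparse} and the inequality $\PP(b_j\ne0)\le n\alpha_j$, we have $\E b_j^s\le Cn\alpha_j$. Therefore $\E R^p\le Cn\,\E\|\xi_1\|^p$. On the other hand, $b_j\le(R/2^j)^{p/s}$, and so $b_j=0$ if $2^j>R$. Consequently
\[\|S_n\|\le\sum_{j:\,2^j\le R}2^j(R/2^j)^{p/s}\le CR.\qedhere\]
\end{proof}

\subsection{Step 2}

We use a standard variance estimate, see \cite[Chapter~11]{BLM13}. We include its derivation from the Efron--Stein inequality and the contraction principle.

\begin{lemma}\label{L:Var}
Let $U_1,\dots,U_m$ be independent symmetric random vectors in $X$ taking finitely many values. Put $Y=\sum U_a$, $B=\max_a\|U_a\|$ and $\sigma^2=\sup_{\|x^*\|\le1}\sum_a\E\,x^*(U_a)^2$. Then
\[\Var\|Y\|\le2\sigma^2+8\|B\|_2\|Y\|_2.\]
\end{lemma}

\begin{proof}
Let $y^*$ be a norming functional of $Y$ and let $U'_a$ be independent copies of $U_a$. By the Efron--Stein inequality,
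\[\begin{split}
\Var\|Y\|&\le\sum_a\E\big(\|Y\|-\|Y-U_a+U'_a\|\big)_+^2\\
&\le\sum_a\E\, y^*(U_a-U'_a)^2\le\E\sup_{\|x^*\|\le1}\sum_ax^*(U_a)^2+\sigma^2.
\end{split}\]
By symmetrization with independent signs $\varepsilon_a$, the last expectation is at most $\sigma^2+2\E\sup_{x^*}|\sum_a\varepsilon_ax^*(U_a)^2|$. The function $u\mapsto u^2$ is $2B$-Lipschitz on $[-B,B]$. So the contraction principle, applied for fixed $U_1,\dots,U_m$, bounds the second summand by $8\,\E[B\|\sum\varepsilon_aU_a\|]\le8\|B\|_2\|Y\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Walks}]
Put $\theta=1/p(X)$ and fix $g$, $n$ and $\delta$.

Suppose first that $\theta=\frac12$, or that $X$ has no finite cotype. Let $u=2$ in the first case and $u=1$ in the second. By the theorems of Dvoretzky \cite{Dvo61} and of Maurey and Pisier \cite{MP76}, respectively, for every $d$ there are $x_1,\dots,x_d\in X$ such that for all scalars $a_i$,
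\[\Big(\sum|a_i|^u\Big)^{1/u}\le\Big\|\sum a_ix_i\Big\|\le2\Big(\sum|a_i|^u\Big)^{1/u}.\]
Take independent increments uniformly distributed among the vectors $\pm g^{1-1/u}x_i$. Their norms are at most $2g^{1-\theta}$. With probability at least $1-n^2/d$ the first $n$ indices are distinct, and then $\|S_j\|\ge g^{1-1/u}j^{1/u}\ge\min\{j,g\}$ for all $j\le n$. This settles both cases.

From now on let $\theta>\frac12$, and let $X$ have cotype $q\in[2,\infty)$. By Lemma~\ref{L:Type}, $(H_\beta)$ fails for each $\beta\in[\frac12,\theta)$. Hence there is a sequence of unit walks and of times $N\to\infty$ along which
\begin{equation}\label{E:Extremal}
\E\|S_N\|\ge N^{\theta-o(1)}.
\end{equation}
All asymptotic notation below refers to this sequence; $X$, $g$ and $n$ stay fixed. By Lemma~\ref{L:Times}(b) we may increase $N$ by a bounded factor, so we assume that $N=(2g)^{2\ell}$ with $\ell\in\bbN$. Let
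\[\mathcal T=\{(2g)^i:\ \ell\le i\le2\ell\}.\]

Suppose that $X$ has Markov type $p$ with constant $K_p$, and let $t\in\mathcal T$. Lemma~\ref{L:Moments} gives $\|S_t\|_{2q}\le C_pt^{1/p}$. The Markov type inequality for the walk $(S_{ti})_i$ gives $\E\|S_N\|\le K_p(N/t)^{1/p}\|S_t\|_2$. Here $1/p$ can be taken arbitrarily close to $\theta$. In view of \eqref{E:Extremal}, there is therefore $L=N^{o(1)}$ with $L\to\infty$ such that
\begin{equation}\label{E:AllScales}
t^\theta/L\le\|S_t\|_2\le\|S_t\|_{2q}\le Lt^\theta\qquad(t\in\mathcal T).
\end{equation}

Let $m=\lceil L^{6q}\rceil=N^{o(1)}$. Let $(Y_t)$ be the sum of $m$ independent copies $(S^a_t)$ of $(S_t)$, and put $\rho(t)=\|Y_t\|_2$. By symmetry, the cotype inequality and H\"older's inequality, there is $c=c(X)>0$ such that
\[\rho(t)^2\ge c^2\,\E\Big(\sum_{a=1}^m\|S_t^a\|^q\Big)^{2/q}\ge c^2m^{2/q}\|S_t\|_2^2.\]
Together with \eqref{E:AllScales} this gives
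\begin{equation}\label{E:Rho}
c\,m^{1/q}t^\theta/L\le\rho(t)\le mLt^\theta\qquad(t\in\mathcal T).
\end{equation}
In particular, $\rho(N)/\rho(\sqrt N)\ge(2g)^{\theta\ell}2^{-o(\ell)}$, which exceeds $g^{\theta\ell}$ for large $N$. So we can choose $t\in\mathcal T\setminus\{N\}$ with $\rho(2gt)\ge g^\theta\rho(t)$. Applying Lemma~\ref{L:Times}(c) to $(Y_{jt})_j$, we get
\begin{equation}\label{E:Window}
\rho(jt)\ge\tfrac14\min\{j,g\}\,g^{\theta-1}\rho(t)\qquad(j\ge1).
\end{equation}

For $1\le j\le n$ we apply Lemma~\ref{L:Var} to $U_a=S^a_{jt}$. By \eqref{E:AllScales} and \eqref{E:Rho},
\[\|B\|_2\le m^{1/(2q)}\|S_{jt}\|_{2q}\le n\,m^{1/(2q)}Lt^\theta\le\frac{n}{cL}\,\rho(t)=o(\rho(t)).\]
The real line has Markov type $2$ with constant $1$ \cite{Bal92}, so $\sigma^2\le mnt$. Since $\theta>\frac12$ and $t\ge\sqrt N$, we obtain
\[\sigma\le N^{o(1)}t^{\frac12-\theta}\rho(t)=o(\rho(t)).\]
Finally, $\rho(jt)\le n\rho(t)$. Thus $\Var\|Y_{jt}\|=o(\rho(t)^2)$, and therefore
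\[\frac{\|Y_{jt}\|-\rho(jt)}{\rho(t)}\longrightarrow0\quad\text{in probability}\qquad(1\le j\le n).\]
By \eqref{E:Window}, for large $N$ the walk $\big(8g^{1-\theta}Y_{jt}/\rho(t)\big)_j$ satisfies the conditions of Definition~\ref{D:Esc} with $D=16g^{1-\theta}$.
\end{proof}

\subsection{Step 3}

In this step we combine the deletion method of Erd\H os \cite{Erd59} with the $\mathbb Z_2$-homology cover, which was used for embeddings of graphs with large girth in \cite{AGS12,Ost12}.

\begin{lemma}\label{L:Local}
Suppose that $X$ has $(g,D)$-escaping walks, and let $k\ge3$. Then there are a finite connected graph $H$, with minimum degree at least $k$ and girth greater than $g^2$, and a map $f:H\to X\oplus_1\ell_2$ such that for all $x,y\in H$,
\[\min\{d_H(x,y),g\}\le\|f(x)-f(y)\|\le2D\,d_H(x,y).\]
\end{lemma}

\begin{proof}
Put $n=g^2$, $\kappa=4k$ and $\delta=1/(2n\kappa^n)$. Take an exact walk as in Definition~\ref{D:Esc}, with transition matrix $P$ and function $f_0:\Omega\to X$. Assign independent labels $x_u$ with law $\pi$ to the vertices $u\in\{1,\dots,V\}$. Given the labels, join distinct vertices $u,w$ independently with probability
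\[\frac\kappa V\cdot\frac{P(x_u,x_w)}{\pi(x_w)}.\]
This number is symmetric in $u$ and $w$, and it is at most $1$ if $V$ is large. The probability that given distinct vertices $u_0,\dots,u_j$ form a path and have labels $y_0,\dots,y_j$ equals
\[(\kappa/V)^j\,\PP(Z_0=y_0,\dots,Z_j=y_j).\]

Call a path of length $j\le n$ from $u$ to $w$ {\it bad} if $\|f_0(x_u)-f_0(x_w)\|<\min\{j,g\}$, or if $j=1$ and this norm exceeds $D$. The expected number of bad paths is at most $2n\kappa^n\delta V=V$. The expected number of cycles of length at most $n$ is bounded independently of $V$, and the expected number of edges is $2k(V-1)$. So for large $V$ there is an outcome in which at least $kV$ edges remain after we delete one edge from each bad path and from each cycle of length at most $n$. Removing vertices of degree less than $k$ one by one, we arrive at a nonempty graph of minimum degree at least $k$. Let $H_0$ be one of its components. It has girth greater than $n$ and contains no bad paths.

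Consider the graph on $V(H_0)\times\{0,1\}^{E(H_0)}$ in which $(u,z)$ and $(w,z')$ are adjacent if $uw$ is an edge of $H_0$ and $z,z'$ differ exactly in the coordinate $uw$. Let $H$ be one of its components. It covers $H_0$, so it has the required degrees and girth. Put $f(u,z)=(f_0(x_u),z)$, where $z$ is regarded as a vector in $\ell_2$. The Lipschitz constant of $f$ is at most $D+1\le2D$.

For $(u,z),(w,z')\in H$, let $I$ be the set of edges at which $z$ and $z'$ differ. If $|I|\ge g^2$, then $\|z-z'\|\ge g$, and we are done. Otherwise $I$ contains no cycle. Since $I$ is the set of edges used an odd number of times by some route from $u$ to $w$, all vertices other than $u$ and $w$ have even degree in $I$. Hence $I$ is a path from $u$ to $w$, which is empty if $u=w$. The lift of this path joins $(u,z)$ to $(w,z')$, so the distance between these vertices is at most $|I|$. As the path is not bad, $\|f_0(x_u)-f_0(x_w)\|\ge\min\{|I|,g\}$.
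\end{proof}

\subsection{The final step of the proof of Theorem~\ref{T:Main}}

Lemma~\ref{L:Local} does not prevent $f$ from contracting distances much larger than $g$. We build a larger graph in which such pairs are joined by shortcuts. The shortcuts run through further copies of $H$, so that no vertices of small degree appear.

\begin{lemma}\label{L:Glue}
Let $g,k\ge3$, and let $H$ be a finite connected graph with minimum degree at least $k$ and girth greater than $2g$. Let $E$ be a finite-dimensional normed space, and let $f:H\to E$ satisfy
\[\min\{d_H(x,y),g\}\le\|f(x)-f(y)\|\le D\,d_H(x,y)\qquad(x,y\in H).\]
Then some finite connected graph $G$ with minimum degree at least $k$ and girth at least $g$ embeds into $E\oplus_1\ell_2$ with distortion at most $CD$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
{\it The graph.} Let $A$ be a maximal set of vertices of $H$ with pairwise distances at least $g$. Each vertex is at distance less than $g$ from $A$. For every $a\in A$ there is a vertex at distance exactly $g$ from $a$, and hence there is $a'\in A\setminus\{a\}$ with $d_H(a,a')\le2g$.

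Fix $R>\max_{a\in A}\|f(a)\|$. Let $B_a$ be the closed ball in $E$ with center $f(a)$ and radius $2R$, and let $\mathcal B=\bigcup_aB_a$. Put $L=Dg$. Since $\mathcal B$ is compact and has no isolated points, there is a finite set $Q\subset\mathcal B$ such that every point of $\mathcal B$ has more than $|A|$ points of $Q$ within distance $L$.

Call an injective map $u:A\to Q$ {\it admissible} if there is $v_u\in E$ such that all the vectors
\[w_u(a)=u(a)-v_u-f(a),\qquad a\in A,\]
have norm at most $2L$. We fix such a $v_u$ for each admissible $u$. To obtain $G$, take one copy $\{u\}\times H$ of $H$ for each admissible $u$, and identify each vertex $(u,a)$, $a\in A$, with the point $u(a)\in Q$.

The graph $G$ is finite and simple, and its degrees are at least $k$. A cycle with at most one vertex in $Q$ lies in one copy of $H$. Any other cycle contains a path which joins two distinct points of $A$ inside one copy. So the girth of $G$ is at least $g$.

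\smallskip
{\it Distances in $G$.} Suppose that $q,q'\in Q$ are within distance $2L$ of a point $y\in\mathcal B$. Write $y=v+f(a)$ with $a\in A$ and $\|v\|\le2R$. For $b\in A\setminus\{a\}$ the point $v+f(b)$ belongs to $\mathcal B$, so we can choose distinct points $u(b)\in Q\setminus\{q,q'\}$ with $\|u(b)-v-f(b)\|\le L$. Each of the choices $u(a)=q$ and $u(a)=q'$ completes $u$ to an admissible map. Thus $q$ and $q'$ are both within distance $2g$ of $u(a')$ in $G$, and
\begin{equation}\label{E:Near}
d_G(q,q')\le4g.
\end{equation}
Taking $y=q$, we also see that every point of $Q$ is a vertex of $G$.

Now let $q\in B_a$ and $q'\in B_b$ be distinct points of $Q$. Put $\ell=\|q-q'\|$, $\lambda=\min\{1,\ell/R\}$ and $z=(1-\lambda)q$. Both balls contain the ball of radius $R$ about the origin. Therefore $z\in B_a$, and also
\[z=(1-\lambda)q'+\lambda\cdot\frac{1-\lambda}{\lambda}(q-q')\in B_b.\]
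Since $\|q-z\|\le3R\lambda\le3\ell$, the broken line $q,z,q'$ lies in $\mathcal B$ and has length at most $7\ell$. Divide it into $\lceil7\ell/L\rceil$ pieces of length at most $L$, and replace each interior division point by a point of $Q$ within distance $L$. Applying \eqref{E:Near} to consecutive points, we get
\begin{equation}\label{E:Far}
d_G(q,q')\le4g+\frac{28}{D}\|q-q'\|\qquad(q,q'\in Q).
\end{equation}
In particular, $G$ is connected.

\smallskip
{\it The embedding.} For $x\in H$ and $a\in A$ put
\[t_a(x)=\max\{g/2-d_H(x,a),0\},\qquad s(x)=\min\{d_H(x,A),g/2\}.\]
For each $x$ at most one of the numbers $t_a(x)$ is nonzero. Let $\{e_u\}\cup\{e_q\}$ be an orthonormal system indexed by the admissible maps and the points of $Q$. Define
\[\begin{split}
F(u,x)&=v_u+f(x)+\frac2g\sum_{a\in A}t_a(x)w_u(a),\\
\Psi(u,x)&=s(x)e_u+\sum_{a\in A}t_a(x)e_{u(a)}.
\end{split}\]
If $u(a)=q$, then $F(u,a)=q$ and $\Psi(u,a)=\frac g2e_q$. So both maps are well defined on $G$. Along an edge, $F$ changes by at most $D+\frac2g\cdot2\cdot2L=9D$, and $\Psi$ changes by at most $2$. Hence
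\[\Phi=(F,D\Psi):G\to E\oplus_1\ell_2\]
is $11D$-Lipschitz.

Fix vertices $(u,x)$ and $(u',x')$. Let $d$ be the distance between them in $G$, and let $\Delta F,\Delta\Psi,\Delta\Phi$ be the differences of the values of our maps at these vertices. We claim that
\begin{equation}\label{E:Small}
\min\{d,g\}\le6\|\Delta\Phi\|.
\end{equation}
If $u=u'$, then, since $u$ is injective and at most two terms of the following sum are nonzero,
\[\begin{split}
\min\{d,g\}\le\|f(x)-f(x')\|&\le\|\Delta F\|+4D\sum_a|t_a(x)-t_a(x')|\\
&\le\|\Delta F\|+6D\|\Delta\Psi\|.
\end{split}\]
If $u\ne u'$, the coordinates $e_u$ and $e_{u'}$ show that $\|\Delta\Psi\|\ge s_0$, where $s_0=\max\{s(x),s(x')\}$. As $D\ge1$, this proves \eqref{E:Small} when $s_0\ge g/4$. Otherwise $x$ and $x'$ are within distance $s_0$ of points $a$ and $b$ of $A$, respectively. If $u(a)=u'(b)$, then $d\le2s_0$. If $u(a)\ne u'(b)$, the coordinate $e_{u(a)}$ shows that $\|\Delta\Psi\|\ge t_a(x)\ge g/4$. This proves \eqref{E:Small} in all cases.

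It remains to consider $d>g$. Choose $q,q'\in Q$ within distance $g$ of our two vertices in $G$. Then $\|q-q'\|\le\|\Delta F\|+18Dg$. By \eqref{E:Far} and \eqref{E:Small},
\[d\le2g+d_G(q,q')\le510g+28\|\Delta F\|\le3088\|\Delta\Phi\|.\]
So the distortion of $\Phi$ is at most $11\cdot3088D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Graphs}]
Lemmas~\ref{L:Local} and~\ref{L:Glue} give a graph $G$ with the required degrees and girth. It embeds into $X_0\oplus_1\ell_2^d$, for some $d$ and some finite-dimensional subspace $X_0\subset X$, with distortion at most an absolute multiple of $D$.

We finish by Mazur's argument. Choose finitely many functionals $x_i^*\in X^*$ of norm one with $\max_i|x_i^*(x)|\ge\|x\|/2$ for all $x\in X_0$, and let $Y$ be the intersection of their kernels. Then
\[\|x+y\|\le\|x\|+\|y\|\le5\|x+y\|\qquad(x\in X_0,\ y\in Y).\]
The space $Y$ is infinite-dimensional, so by Dvoretzky's theorem it contains a $2$-isomorphic copy of $\ell_2^d$. Hence $X_0\oplus_1\ell_2^d$ embeds into $X$ with distortion at most $10$.
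\end{proof}

This completes the proof of Theorem~\ref{T:Main}.

\section{Proofs of Corollary~\ref{C:Super} and Theorem~\ref{T:Sum}}

\begin{proof}[Proof of Corollary~\ref{C:Super}]
If $X$ is superreflexive, then it has Markov type $p>1$ by Theorem~\ref{T:OAI}, and $\gamma_X(g)\to\infty$ by \eqref{E:Lower}. If $X$ is not superreflexive, then it is infinite-dimensional, and $p(X)=1$ by Theorem~\ref{T:OAI}. Theorem~\ref{T:Main} with $k=g$ gives the required graphs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Sum}]
Put $M=M_X(g)$. Summing over coordinates, we see that $M_{\ell_2(X)}(g)=M$, so the lower bound follows from \eqref{E:Drift}.

The triangle inequality gives $M\le g$. Lemma~\ref{L:Lift}, applied to the simple random walk on a line in $X$, gives $M\ge\sqrt g$. Since $\gamma_{\ell_2(X)}$ is nondecreasing and $g/M\ge1$, it suffices to prove the upper bound for $g\ge16$, and then $M\ge4$.

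Choose a walk in $X$ with $\|S_1\|_2=1$ and $\|S_n\|_2\ge M/2$ for some $n\le g$. Let $n'$ be the even number in $\{n,n+1\}$. Then $\|S_{n'}\|_2\ge M/4$, and by Lemma~\ref{L:Times}(c),
\[\|S_j\|_2\ge\frac{M}{16g}\min\{j,g\}\qquad(j\ge1).\]
For independent copies $(S_j^a)$ of this walk, consider the walk
\[Y_j=\frac{32g}{M\sqrt m}\,(S_j^1,\dots,S_j^m,0,0,\dots)\]
in $\ell_2(X)$. By the law of large numbers, for each $j$ the norm $\|Y_j\|$ tends in probability to $32g\|S_j\|_2/M$ as $m\to\infty$. This limit is at least $2\min\{j,g\}$, and it equals $32g/M$ for $j=1$. So $\ell_2(X)$ has $(g,64g/M)$-escaping walks, and Proposition~\ref{P:Graphs} gives the upper bound.

The last assertion follows because $X$ has Markov type $2$ exactly when $\sup_gM_X(g)/\sqrt g<\infty$.
\end{proof}

\end{document}
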